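\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}
\usepackage[parfill]{parskip}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
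\newcommand{\SU}{\operatorname{SU}}
\newcommand{\Fl}{\operatorname{Fl}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}

\title{The Limit $F$-signature of Moduli Spaces of Parabolic Bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the $F$-signature of the Fano moduli space of parabolic bundles with complete flags converges as the characteristic tends to infinity, for every pointed curve and in every rank. The limit is the largest value allowed by the volume, and the Frobenius $\alpha$-invariant tends to $1/2$. For moduli spaces of vector bundles with fixed determinant we deduce that the $F$-signature stays bounded away from zero. The main tool is an identity between the Frobenius trace along a Hecke correspondence and the $p$-curvature of the quantised Hitchin system.
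\end{abstract}

\maketitle

\section{Introduction}

\subsection{} The $F$-signature $s(R)$ of a singularity in characteristic $p$ was defined by Huneke and Leuschke \cite{HL}, and shown to exist by Tucker \cite{Tu}. It is the asymptotic proportion of free summands in the iterated Frobenius direct images of $R$. A complex log terminal singularity has reductions $R_p$ for all large $p$, and very little is known about the numbers $s(R_p)$. In general it is open whether they converge, and even whether they stay away from zero, a question raised by Carvajal-Rojas, Schwede and Tucker \cite{CRST}.

For the anticanonical cone over a Fano variety $Y$, Pande \cite{Pa} related this problem to a Frobenius version $\alpha_F$ of Tian's $\alpha$-invariant. This invariant never exceeds $1/2$, and it determines the $F$-signature when it equals $1/2$. To bound it from below one has to split Frobenius globally along every effective divisor of small enough degree. Information about the singularities of these divisors does not suffice for that.

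This paper solves the problem for one family of Fano varieties. Let $X$ be any smooth projective complex curve of genus $g$ with $n\geq1$ marked points. Let $M$ be the moduli space of parabolic bundles of rank $r$ and fixed determinant, with complete flags and equally spaced weights, and let $N$ be its dimension. We assume $(r-1)(2g-2+n)\geq3$, which for hyperbolic pointed curves leaves out five cases of dimension at most two. We prove in Theorem \ref{main} that
\[
\alpha_F(M_p)=\frac12+O(1/p),\qquad s(M_p)=\frac{(-K_M)^N}{2^N(N+1)!}+O(1/p).
\]
In particular the limit exists and does not depend on the pointed curve.

For $r=2$, $g=0$ and $n=2d+3$, the space $M$ is the variety of $(d-1)$-planes in an arbitrary smooth intersection of two quadrics in $\PP^{2d+2}$ \cite{Ca}. Thus every quartic del Pezzo surface has limit $F$-signature $1/6$.

For the moduli spaces $\SU_X(r,\Lambda)$ of vector bundles we obtain a positive answer to the question of Carvajal-Rojas, Schwede and Tucker. When $\Lambda$ is trivial we also find that $\alpha_F$ tends to $1/(2r)$ (Theorem \ref{vectorbundles}). We do not prove that the $F$-signature of $\SU_X(r,\Lambda)$ converges.

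\subsection{} The limit $F$-signature has been computed for quotient singularities \cite{HL}, for toric singularities \cite{VK} and for diagonal hypersurfaces \cite{CSTZ}; see also \cite{Pa}, and \cite{LiP} for further cases of positivity. These computations rely on a large symmetry group or on explicit equations, and neither is available for $M$ in general. Sun and Zhou \cite{SZ} showed that moduli spaces of parabolic bundles are of globally $F$-regular type. This gives $s(M_p)>0$ for each large $p$, with no uniform bound.

Several ideas used below come from elsewhere. The triviality of the Frobenius direct image of the Steinberg line bundle on a flag variety is due to Andersen \cite{An} and Haboush \cite{Ha}. The quantised Hitchin system \cite{BD} was related to $p$-curvature by Bezrukavnikov and Travkin \cite{BT}. Opers with nilpotent $p$-curvature were studied by Mochizuki \cite{Mo} and by Joshi and Pauly \cite{JP}; in rank two, our spikes and our function $h$ are Mochizuki's spikes and square Hasse invariant. Finally, the trace in Section \ref{bigproof} is a characteristic $p$ counterpart of the Hecke operators of Etingof, Frenkel and Kazhdan \cite{EFK}.

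\subsection{} Section \ref{signature} recalls the two invariants and reduces their study to the first power of Frobenius. Section \ref{opers} introduces the moduli stack and the quantised Hitchin system, twisted at a bounded number of auxiliary points. The eigenvalues of this system are opers with nilpotent $p$-curvature. When the auxiliary points are general, the $p$-curvature degenerates only in the simplest way (Proposition \ref{general}). It is this use of auxiliary points that lets us keep the pointed curve arbitrary.

In Section \ref{splitting} we describe a Frobenius direct image on the moduli stack by a representation of a current group. The main results follow once the relevant summand of this representation is known to be trivial. This is Theorem \ref{key}, which is proved in Section \ref{bigproof}. Two self-contained arguments are given in the appendices.

\subsection{} We end with our conventions on reduction modulo $p$. All complex data are spread out over a finitely generated subring $B\subset\CC$. A statement holds \emph{for almost all $k$} if, after enlarging $B$, it holds for every homomorphism from $B$ to an algebraically closed field $k$ of characteristic $p>0$. In particular finitely many primes may be discarded, and we obtain no effective bound for them. The constants implied by $O(1/p)$ do not depend on $k$. Our invariants do not change when $k$ is enlarged, so we take $k$ uncountable. The absolute Frobenius is denoted by $F$.

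\section{The $F$-signature and the Frobenius $\alpha$-invariant}\label{signature}

\subsection{Definitions}
Let $Y$ be a globally $F$-regular projective variety of dimension $N\geq1$ over $k$, such that $\omega_Y^{-1}$ is an ample line bundle. Put $R_a=H^0(Y,\omega_Y^{-a})$. Let $I_e(a)\subset R_a$ be the common kernel of all maps $F^e_*\omega_Y^{-a}\to\cO_Y$. Let $d_e$ be the largest $d$ such that $I_e(a)=0$ for all $a\leq d$. The $F$-signature of $\bigoplus R_a$ and the Frobenius $\alpha$-invariant of $Y$ are given by \cite{LeP,Pa}
\[
s(Y)=\lim_{e\to\infty}\frac{1}{p^{e(N+1)}}\sum_{a\geq0}\dim R_a/I_e(a),\qquad
\alpha_F(Y)=\lim_{e\to\infty}\frac{d_e}{p^e}.
\]

\begin{lemma}[cf. \cite{Pa}]\label{bounds}
We have $\alpha_F(Y)\leq1/2$ and
\[
\frac{2\,\alpha_F(Y)^{N+1}(-K_Y)^N}{(N+1)!}\leq s(Y)\leq\frac{(-K_Y)^N}{2^N(N+1)!}.
\]
\end{lemma}
\begin{proof}
Put $q=p^e$. By duality, the maps $F^e_*\omega_Y^{-a}\to\cO_Y$ are those of the form $w\mapsto\Tr(ww')$ with $w'\in R_{q-1-a}$, where $\Tr$ is the trace of $F^e$. Hence $R_a/I_e(a)$ is dual to $R_{q-1-a}/I_e(q-1-a)$, and vanishes for $a\geq q$. Its dimension is at most $\dim R_a$, with equality for $a\leq d_e$. All three claims now follow from $\dim R_a\sim(-K_Y)^Na^N/N!$.
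\end{proof}

\subsection{Reduction to the first Frobenius}
\begin{lemma}\label{first}
Let $Y$ be a complex Gorenstein Fano variety with rational singularities. There is a constant $C$ such that $\alpha_F(Y_k)\geq(d_1(Y_k)-C)/p$ for almost all $k$.
\end{lemma}
\begin{proof}
For almost all $k$ the variety $Y_k$ is globally $F$-regular \cite{Sm}. Choose $c$ and $\theta_0,\dots,\theta_N\in R_c$ such that the functions $u_i=\theta_i/\theta_0$ have independent differentials. For almost all $k$, the monomials $u^{\mathbf i}$ with exponents less than $p$ form a basis of the function field over its $p$-th powers.

Let $0\neq w\in R_a$ and put $a'=\lceil a/p\rceil+Nc$. The integer $pa'+p-1-a-Nc(p-1)$ is at least $p-1$, so for large $p$ there is a non-zero section $w'$ of this degree. Multiplication by $w'\theta_0^{N(p-1)}u^{\mathbf i}$ followed by the trace is a map $F_*\omega_Y^{-a}\to\omega_Y^{-a'}$. For some $\mathbf i$ it does not kill $w$.

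We have $a'\leq a/p+Nc+1$. Put $C=2(Nc+1)$. After $e-1$ such steps, $w$ has become a non-zero section of degree at most $a/p^{e-1}+C$. Therefore $d_e\geq p^{e-1}(d_1-C)$.
\end{proof}

\section{The quantised Hitchin system in positive characteristic}\label{opers}

\subsection{Basic facts about the moduli space}\label{basic}
Let $D\subset X$ be a set of $n\geq1$ points, put $\kappa=2g-2+n$, and assume throughout that $r\geq2$ and $(r-1)\kappa\geq3$. Write $K$ for the canonical bundle of $X$. Let $\cM$ be the stack of rank $r$ bundles with trivialised determinant and a complete flag at each point of $D$. It is smooth and irreducible of dimension
\[
N=\tbinom r2\kappa+(r-1)(g-1).
\]
We denote its canonical bundle by $\omega$ and the universal bundle by $\cE$. Stability refers to the weights $0,1/r,\dots,(r-1)/r$ at each point. Over $\CC$ the semistable locus has a projective moduli space $M$, and the stable locus $\cM^s$ is a $\mu_r$-gerbe over a smooth open set $M^s\subset M$.

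\begin{proposition}\label{codim}
In every characteristic, the complement of $\cM^s$ has codimension at least two. The variety $M$ is a Gorenstein Fano variety with rational singularities, $M\setminus M^s$ has codimension at least two, and $\omega$ descends to $\omega_M$.
\end{proposition}
\begin{proof}
Consider an extension of parabolic bundles, with sub-bundle $E'$ and quotient $E''$ of ranks $r',r''$ and degrees $d',d''$. For $x\in D$, let $i_x$ count the pairs of a weight of $E'$ and a smaller weight of $E''$ at $x$. The stack of such extensions has dimension $N-c$, where
\[
c=-\chi\bigl(\mathcal Hom_{\rm par}(E',E'')\bigr)=r''d'-r'd''+r'r''(g-1)+\textstyle\sum_x i_x.
\]
On the other hand, the parabolic slopes satisfy
\[
r'r''\bigl(\mu_{\rm par}(E')-\mu_{\rm par}(E'')\bigr)=r''d'-r'd''+\textstyle\sum_x(i_x-r'r''/2).
\]
If this is non-negative, then $c\geq r'r''\kappa/2>1$. This proves the first claim. The other claims are \cite[Proposition 3.6]{SZ}, whose proof uses its numerical hypothesis only to obtain this bound on the codimension.
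\end{proof}

A flag at $x$ is the same as a periodic chain of lattices. Shifting the chain and tensoring by a line bundle shows that any other determinant leads to the same $\cM$ and $M$. Forgetting one of the $r$ lattices in a period defines a $\PP^1$-bundle $q\colon\cM\to\cM'$. We call these $nr$ maps the \emph{elementary fibrations}. The bundle $\omega$ has degree $-2$ on their fibres.

Put $A=H^0(X\setminus D,\cO)$, and let $\Gamma$ be the group functor $R\mapsto\SL_r(A\otimes R)$. Trivialisations over $X\setminus D$ form a $\Gamma$-torsor $\Fl\to\cM$, where $\Fl$ is a product of $n$ affine flag varieties \cite{He}. The ind-scheme $\Fl$ is the increasing union of its Schubert varieties, which are normal and projective \cite{Fa}. Their Bott--Samelson resolutions parametrise chains of fibres of elementary fibrations. In particular any two points of $\cM$ are joined by such a chain.

\subsection{The Hamiltonians}
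Let $\Omega$ be the kernel of $\SL_r[\tau^{-1}]\to\SL_r$. In characteristic zero, the distributions on $\Omega$ supported at $1$ form the enveloping algebra $U$ of $\tau^{-1}\mathfrak{sl}_r[\tau^{-1}]$. We view $\mathfrak{sl}_r$ as a quotient of $\mathfrak{gl}_r$, and write $e_{ab}[-l]=e_{ab}\tau^{-l}$. The algebra $U$ has a derivation $\partial$, with $\partial e_{ab}[-l]=l\,e_{ab}[-l-1]$. It contains the Feigin--Frenkel centre $\mathfrak z$. By \cite[Theorem 3.1]{CM}, the differential algebra $\mathfrak z$ is generated by the coefficients of the column determinant
\[
\mathbf L=\operatorname{cdet}\bigl(\delta_{ab}\partial+e_{ab}[-1]\bigr)=\partial^r+S_2\partial^{r-2}+\dots+S_r.
\]

Put $m=3r^2\kappa$, choose distinct points $z=(z_1,\dots,z_m)$ of $X\setminus D$, and let
\[
\cW=\cE_{z_1}\otimes\dots\otimes\cE_{z_m}.
\]
Let $t$ be an \'etale coordinate on $X$, let $y\notin D$, and put $\tau=t-t(y)$. Given a point $E$ of $\cM$ with a formal trivialisation at $y$, regluing at $y$ defines a map $\Omega\to\cM$. The pull-back of $\omega$ is canonically constant, and so is that of $\cW$ if $y\notin z$. A local section $\psi$ of $\omega^{1/2}\otimes\cW$ thus gives a formal function $\psi_{E,y}$ on $\Omega$. For $S\in\mathfrak z$ put
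\begin{equation}\label{action}
(S(y)\psi)(E)=\langle S,\psi_{E,y}\rangle.
\end{equation}

\begin{theorem}[Feigin--Frenkel, Beilinson--Drinfeld, Frenkel--Gaitsgory]\label{BD}
Over $\CC$ the following hold.
\begin{enumerate}[(a)]
\item The $S(y)$ are commuting global differential operators on $\omega^{1/2}\otimes\cW$, and $S\mapsto S(y)$ is a homomorphism of differential algebras.
\item As an operator from $K^{(1-r)/2}$ to $K^{(1+r)/2}$, with coefficients in the commutative algebra which they generate, $\mathbf L$ does not depend on $t$.
\item This operator has regular singularities. At $D$ all its exponents equal $(r-1)/2$. At $z_j$ its exponents are $-1/r+\{0,1,\dots,r-2,r\}$, and no logarithms occur.
\end{enumerate}
\end{theorem}
For (a) and (b) see \cite{BD} and \cite[Chapters 10 and 18]{FBZ}. The Laurent expansions of $\mathbf L$ at $D$ and at $z_j$ are given by the action of the centre on the Verma module of weight $-\rho$ and on a fundamental Weyl module, and (c) is the description of these actions in \cite[Chapter 9]{Fr} and \cite{FG}. The opposite sign convention replaces $\cW$ by its dual, which would affect nothing below.

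On $\cM^s$, the theorem amounts to finitely many identities between finitely many operators, all algebraic in $z$. They therefore persist for almost all $k$ and general $z\in X(k)^m$. Since $1/2=(1-p)/2$ in $k$, the reduced operators act on
\[
\cL=\omega^{(1-p)/2}\otimes\cW.
\]
They are linear over $p$-th powers, so they also act on $\cL\otimes F^*\cG$ for every vector bundle $\cG$. By Proposition \ref{codim} they act on its sections over all of $\cM$.

Formula \eqref{action} remains true over $k$ for every differential polynomial $S$ in $S_2,\dots,S_r$ with integer coefficients, whatever its order. Indeed both sides are defined over $B$, as sections of a $B$-flat sheaf of crystalline differential operators, and they agree over $\CC$.

\subsection{The eigenvalues}
We now work over $k$. A joint eigenvector of the Hamiltonians turns $\mathbf L$ into a scalar operator $L$ with the properties in Theorem \ref{BD}(b) and (c).

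Choose $\zeta$ with $\zeta^r\cong\cO(-\sum z_j)$, and put $\ell=K(D)^{(r-1)(1-p)/2}\otimes\zeta$. We can regard $L$ as an operator on $\ell^{-1}$. Its exponents are then zero at $D$, and $0,\dots,r-2,r$ at $z_j$. Let $\sigma$ be the generator of the differential module defined by $L$. Extend this module across $D$ by the span of the $(t\partial)^i\sigma$, and across $z_j$ by the span of $\sigma,\dots,\partial^r\sigma$. The latter is stable under $\partial$ because there are no logarithms.

After tensoring by the Frobenius pull-back of a line bundle of degree zero, we may assume that $\ell$ does not depend on $z$. The result is an object of the following kind.

\begin{definition}
A \emph{$z$-oper} consists of a rank $r$ bundle $\cV$ on $X$, a connection $\nabla$ with logarithmic poles along $D$ and regular nilpotent residues, and a map $\sigma\colon\ell\to\cV$ whose Wronskian
\[
\sigma\wedge\nabla\sigma\wedge\dots\wedge\nabla^{r-1}\sigma\in H^0\bigl(\det\cV\otimes\ell^{-r}\otimes K(D)^{\binom r2}\bigr)
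\]
has divisor $\sum z_j$. It is \emph{nilpotent} if its $p$-curvature $\Psi$ is nilpotent.
\end{definition}

For large $p$, the inverse Cartier transform is an equivalence from nilpotent logarithmic Higgs bundles $(E,\theta)$ of rank $r$ to logarithmic connections with nilpotent residues and nilpotent $p$-curvature. It is defined in families, and locally it identifies $\Psi$ with $\pm F^*\theta$ (\cite{OV}, \cite[Appendix]{LSYZ}).

For a nilpotent $z$-oper, the value of $\Psi$ at a point of $D$ is minus the residue, so it is regular there. Hence the kernels of the powers of $\theta$ form a complete flag, with graded pieces $L_1,\dots,L_r$. Let $Z_i$ be the divisor of $\theta\colon L_{i+1}\to L_i\otimes K(D)$. We call $Z=\sum Z_i$ the \emph{spike divisor}. The zero divisor of $\Psi^{r-1}$ is $pZ$.

\begin{proposition}\label{general}
If $p>rm$ and $z$ is very general, every nilpotent $z$-oper has a reduced spike divisor.
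\end{proposition}
\begin{proof}
We first compute $h^0(\ell^{-1}\otimes\cV)$. The Wronskian gives $\deg(\ell^{-1}\otimes\cV)=m-\binom r2\kappa$. The Wronskian of $\sigma$ in a locally free quotient connection $\cV'$ is non-zero, so
\[
\mu(\cV')\geq\deg\ell-(r-1)\kappa/2=\mu(\cV)-m/r.
\]
The degrees of $\cV$ and $\cV'$ are divisible by $p$, as the residues are nilpotent. If $\mu(\cV')<\mu(\cV)$, the difference would be at least $p/r^2>m/r$. Thus $(\cV,\nabla)$ is semistable.

No proper step of the Harder--Narasimhan filtration of $\cV$ is then horizontal, so consecutive slopes differ by at most $\kappa$. All slopes of $\ell^{-1}\otimes\cV$ are therefore at least $3r\kappa-\frac32(r-1)\kappa>2g-2$. By Riemann--Roch,
\[
h^0(\ell^{-1}\otimes\cV)=m-\tbinom r2\kappa-r(g-1)=m-N-(g-1).
\]

Next we count Higgs bundles with given $Z_1,\dots,Z_{r-1}$. The associated graded Higgs bundle is determined by $L_1$, which varies in a stack of dimension $g-1$. Let $\mathfrak n$ be the bundle of endomorphisms which strictly lower the flag, and let $\mathfrak n'=[\mathfrak n,\mathfrak n]$. Deformations which fix the graded object are governed by the complex
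\[
\operatorname{ad}\theta\colon\mathfrak n\longrightarrow\mathfrak n'\otimes K(D).
\]
This map is generically surjective, so $\mathbb H^2$ vanishes. The stack of Higgs bundles with given graded object is thus smooth of dimension
\[
\chi(\mathfrak n'\otimes K(D))-\chi(\mathfrak n)=\tbinom{r-1}2\kappa+\sum_{i=1}^{r-1}(\kappa-\deg Z_i+g-1)=N-\deg Z.
\]

Adding the three contributions, the triples $(\cV,\nabla,\sigma)$ with given $Z_i$ and arbitrary $z$ form a stack of dimension at most $m-\deg Z$. They have no automorphisms, since $\sigma$ is a cyclic vector. Tuples $(Z_i)$ of given degrees with non-reduced sum depend on $\deg Z-1$ parameters. So the triples with non-reduced $Z$ form countably many families of dimension at most $m-1$, and a very general $z$ does not occur among their Wronskian divisors.
\end{proof}

\subsection{A formula for the $p$-curvature}
Let $g_j\in\mathfrak z$ be the coefficient of $\partial^{r-1}$ in the remainder of $\partial^{j+r-1}$ modulo the left ideal generated by $\mathbf L$. It is an integral differential polynomial in the $S_i$. For a formal function $f$ on $\Omega$, a column vector $v$ and a row vector $\xi$, expand
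\[
f\Bigl(\bigl(1-\xi v/\tau\bigr)^{-1/r}\bigl(1-v\xi/\tau\bigr)\Bigr)=\sum_{a,b\in\mathbb N^r}c_{ab}(f)\,v^a\xi^b.
\]
The functionals $c_{ab}$ are defined over $\ZZ[1/r]$, and vanish unless $|a|=|b|$. The following identity is proved in Appendix \ref{appgreen}.

\begin{proposition}\label{green}
We have $\langle g_j,f\rangle=\sum_{|a|=j}a_1!\cdots a_r!\;c_{aa}(f)$.
\end{proposition}

Put $h=g_{(r-1)(p-1)}$.

\begin{corollary}\label{hasse}
Over $k$ the following hold.
\begin{enumerate}[(a)]
\item The $z$-oper of a joint eigenvector in $H^0(\cM,\cL\otimes F^*\cG)$ is nilpotent.
\item Put $\xi=(1,w_2,\dots,w_r)$ and $v=(-\sum u_iw_i,u_2,\dots,u_r)^t$. Then $(-1)^{r-1}\langle h,f\rangle$ is the coefficient of $\prod(u_iw_i)^{p-1}$ in $f(1-v\xi/\tau)$.
\end{enumerate}
\end{corollary}
\begin{proof}
(a) If $j>r(p-1)$, every term in Proposition \ref{green} has some $a_i\geq p$, so $g_j$ acts by zero. Locally $\Psi=\nabla_\partial^p$. Hence $\Psi^r\sigma$ and all its derivatives have zero last coordinate in the basis $\sigma,\dots,\nabla^{r-1}\sigma$. This forces $\Psi^r\sigma=0$. Since $\Psi$ is horizontal and $\sigma$ is cyclic, $\Psi^r=0$.

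(b) Here $\xi v=0$. A monomial $v^a\xi^b$ with $|a|=|b|$ contributes only if $a=b$, $|a|=(r-1)(p-1)$ and $a_i<p$ for $i\geq2$. Its contribution is then
\[
(-1)^{a_1}\,a_1!\Big/\prod_{i\geq2}(p-1-a_i)!.
\]
By Wilson's theorem $c!\,(p-1-c)!=(-1)^{c+1}$, so this equals $(-1)^{r-1}a_1!\cdots a_r!$. Terms with some $a_i\geq p$ vanish on both sides.
\end{proof}

We also write $h$ for the eigenvalue of $h$. In the coordinate $t$ it is the rational function
\[
h=\frac{\sigma\wedge\dots\wedge\nabla^{r-2}\sigma\wedge\Psi^{r-1}\sigma}{\sigma\wedge\dots\wedge\nabla^{r-2}\sigma\wedge\nabla^{r-1}\sigma}.
\]
This expression does not change when $\sigma$ is multiplied by a rational function, so the twists made above do not affect it.

\begin{lemma}\label{order}
For a nilpotent $z$-oper and $y\notin D$ we have $\ord_yh\leq p\mult_yZ+3r-2$.
\end{lemma}
\begin{proof}
The line bundles $\ker\Psi$ and $\cV/\ker\Psi^{r-1}$ have zero $p$-curvature, so they have horizontal frames near $y$. Thus $\Psi^{r-1}=\phi\cdot\varepsilon\otimes\eta$, where the vector $\varepsilon$ and the covector $\eta$ are horizontal and non-zero at $y$, and $\ord_y\phi=p\mult_yZ$. Put $\sigma'=\sigma\wedge\dots\wedge\nabla^{r-2}\sigma$. The numerator of $h$ is $\phi\cdot\eta(\sigma)\cdot(\sigma'\wedge\varepsilon)$.

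In a coframe containing $\eta$, one row of the Wronskian matrix of $\sigma$ consists of $\eta(\sigma)$ and its first $r-1$ derivatives. The Wronskian vanishes to order at most one, so $\ord_y\eta(\sigma)\leq r$. The Wronskian of $\sigma'$ in $\Lambda^{r-1}\cV$ is, up to sign, the $(r-1)$-th power of that of $\sigma$. The same argument, with a horizontal frame of $\det\cV$, gives $\ord_y(\sigma'\wedge\varepsilon)\leq2r-2$.
\end{proof}

\section{Splitting Frobenius on the moduli space}\label{splitting}

\subsection{The Frobenius direct image}
For a non-zero ideal $J\subset A$, we regard $G_J=\SL_r(A/J)$ as an algebraic group over $k$. It is smooth, connected and perfect, and $\Gamma(k)\to G_J(k)$ is surjective. Trivialisations over $\Spec A/J$ form a $G_J$-torsor on $\cM$. A representation $Q$ of $G_J$ therefore defines a vector bundle $\underline Q$. Since $\Fl$ has only constant functions, $H^0(\cM,\underline Q)=Q^{G_J}$.

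The Frobenius of $\cM$ is not representable. Nevertheless $F_*$ commutes with flat base change, and $\cF=F_*\cL$ is coherent: on a smooth chart it is a subsheaf of the Frobenius direct image computed on that chart.

\begin{proposition}\label{evaluation}
There are $J$ and a representation $P$ of $G_J$ with $\cF\cong\underline P$.
\end{proposition}
\begin{proof}
Let $q\colon\cM\to\cM'$ be an elementary fibration. On its fibres $\cL$ is a sum of copies of $\cO(p-1)$, whose Frobenius direct image on $\PP^1$ is trivial. So the direct image of $\cL$ under the relative Frobenius of $q$ is the pull-back of $q_*\cL$. Flat base change gives
\[
\cF\cong q^*F_*q_*\cL.
\]
The fibre dimension of $\cF$ is thus constant along all elementary fibrations, hence constant, and $\cF$ is locally free.

By induction along the tower, the same formula shows that $\cF$ becomes trivial on every Bott--Samelson variety. It is then trivial on every Schubert variety, by normality. Its pull-back to $\Fl$ is therefore $P\otimes\cO$, where $P=H^0(\Fl,\cF)$. The descent datum is a homomorphism of group functors $\Gamma\to\GL(P)$. By Lemma \ref{current} it factors through some $G_J$.
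\end{proof}

Each point of $\Spec A/J$ contributes a central subgroup $\mu_r$ to $G_J$. Let $P_0$ be the direct summand of $P$ on which all of these act trivially. It contains the invariants.

\begin{theorem}\label{key}
For almost all $k$ and very general $z$, the group $G_J$ acts trivially on $P_0$.
\end{theorem}

The proof is given in Section \ref{bigproof}.

\begin{corollary}\label{split}
There is an integer $b$ with the following property, for almost all $k$. If $a\leq(p-1)/2-b$ and $w\in H^0(\cM_k,\omega^{-a})$ is non-zero, then some map $F_*\omega^{-a}\to\cO$ sends $w$ to $1$.
\end{corollary}
\begin{proof}
Since $r$ divides $m$, the bundle $\cW$ descends to $M^s$, and it extends to a coherent sheaf on $M$, in a family over the space of all $z$. As $\omega_M^{-1}$ is ample, some fixed twist of this sheaf is globally generated. Spreading out, we find $b$ such that $\omega^{-c}\otimes\cW$ has a non-zero section on $\cM^s_k$, for all $c\geq b$, almost all $k$ and general $z$. By Proposition \ref{codim} such a section $\vartheta$ extends to $\cM_k$.

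Take $c=(p-1)/2-a$ and $z$ very general. Then $w\vartheta$ is a non-zero element of $H^0(\cF)=P^{G_J}=P_0$. Since $\underline{P_0}$ is a trivial direct summand of $\cF$, some map $\cF\to\cO$ sends $w\vartheta$ to $1$. Compose it with multiplication by $\vartheta$.
\end{proof}

\subsection{The limits}
We can now prove the results announced in the introduction.

\begin{theorem}\label{main}
Let $X$ be a smooth projective complex curve of genus $g$ with $n\geq1$ marked points, and let $r\geq2$ satisfy $(r-1)(2g-2+n)\geq3$. Let $M$ be the moduli space of semistable parabolic bundles of rank $r$ and fixed determinant, with complete flags and weights $0,1/r,\dots,(r-1)/r$. Put $N=\dim M$. There is a constant $C$ such that, for almost all $k$,
\[
0\leq\frac12-\alpha_F(M_k)\leq\frac Cp,\qquad
0\leq\frac{(-K_M)^N}{2^N(N+1)!}-s(M_k)\leq\frac Cp.
\]
\end{theorem}
\begin{proof}
By Proposition \ref{codim}, $H^0(M_k,\omega_M^{-a})=H^0(\cM_k,\omega^{-a})$. A map as in Corollary \ref{split} restricts to $\cM^s_k$, descends to $M^s_k$, and extends to $M_k$ by normality. So $d_1(M_k)\geq(p-1)/2-b$. Now apply Lemmas \ref{first} and \ref{bounds}.
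\end{proof}

\begin{theorem}\label{vectorbundles}
Let $g,r\geq2$ with $(g,r)\neq(2,2)$. Let $Y=\SU_X(r,\Lambda)$ be the moduli space of semistable bundles of rank $r$ and determinant $\Lambda$, and put $d=\dim Y$. There is a constant $C$ such that, for almost all $k$,
\[
\alpha_F(Y_k)\geq\frac1{2r}-\frac Cp,\qquad
s(Y_k)\geq\frac{2\,(-K_Y)^d}{(2r)^{d+1}(d+1)!}-\frac Cp.
\]
If $\Lambda$ is trivial, then also $\alpha_F(Y_k)\leq1/(2r)$.
\end{theorem}
\begin{proof}
Take $D=\{x\}$. The lattices of the chain give flag bundles $\pi_i\colon\cM\to\cU_i$ for $0\leq i<r$, where $\cU_i$ is the stack of bundles with determinant $\cO(-ix)$. Write $\omega_i$ for its canonical bundle. The non-stable locus of $\cU_i$ has codimension at least two, and its moduli space is a Gorenstein Fano variety with rational singularities \cite{DN}. The variety $Y$ is the moduli space of some $\cU_j$.

The bundle $\pi_i^*\omega_i$ has degree $-2r$ on the fibres of the $i$-th elementary fibration, and degree zero on the others. These degrees determine a line bundle on $\cM$ \cite{LS}, so $\omega^r\cong\bigotimes_i\pi_i^*\omega_i$. Hence for some $\nu>0$ the bundle $\omega^{-r\nu}\otimes\pi_j^*\omega_j^{\nu}$ has a non-zero section $\vartheta$, and this remains true for almost all $k$.

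Let $w$ be a non-zero section of $\omega_j^{-a}$. Multiply it by a section of bounded degree, so that its degree $a'$ is divisible by $\nu$, and then by $\vartheta^{a'/\nu}$. This gives a non-zero section of $\omega^{-ra'}$. If $ra'\leq(p-1)/2-b$, Corollary \ref{split} provides a map $F_*\pi_j^*\omega_j^{-a}\to\cO$ which sends $w$ to $1$. Since $\pi_{j*}\cO=\cO$, it can be pushed forward to $\cU_j$, and from there it passes to $Y_k$ as before. Thus $d_1(Y_k)\geq p/(2r)-O(1)$, and Lemmas \ref{first} and \ref{bounds} give the two lower bounds.

If $\Lambda$ is trivial, then $-K_Y\sim2r\Theta$ for an effective divisor $\Theta$ \cite{DN}. The section with divisor $2ra\Theta$ lies in $I_e(a)$ as soon as $2ra\geq p^e$, which gives the upper bound.
\end{proof}

\section{Proof of Theorem \ref{key}}\label{bigproof}

We take $p>rm$ and $z$ as in Proposition \ref{general}, and write $G=G_J$. Suppose that $G$ acts non-trivially on $P_0$. We shall produce a nilpotent $z$-oper whose spike divisor is not reduced.

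\subsection{An eigenvector}
Let $P'\subset P_0$ be minimal among the subrepresentations on which $G$ acts non-trivially. Then $P'/(P')^G$ is simple. Since $G$ is perfect, $P'$ has no non-zero trivial quotient. The dual $Q$ of $P'$ therefore has the following properties:
\begin{itemize}
\item $Q^G=0$;
\item $Q$ has a non-trivial simple subrepresentation $Q'$ such that $G$ acts trivially on $Q/Q'$.
\end{itemize}
Both $Q$ and $Q'$ are representations of $\PGL_r(A/J)$. The unipotent radical acts trivially on $Q'$, so $Q'$ is a tensor product of simple representations of $\PGL_r$, indexed by the points of $\Spec A/J$. Fix a point $y$ whose factor is non-trivial, and a coordinate $t$ centred at $y$. The point $y$ is not in $D$, but it may be one of the $z_j$.

The space $H^0(\cM,\cL\otimes F^*\underline Q)=H^0(\cM,\cF\otimes\underline Q)$ is finite-dimensional, and the inclusion $P'\subset P$ shows that it is not zero. Let $\psi$ be a joint eigenvector of the Hamiltonians in it. Its $z$-oper is nilpotent by Corollary \ref{hasse}(a). Choose a stable point $E$ with $\psi(E)\neq0$, and trivialise $E$ over $X\setminus D$.

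\subsection{A family of Hecke modifications}
Let $T=\Spec k[[t_1,t_2]]$, and let $y_1,y_2$ be the $T$-points of $X$ with coordinates $t_1,t_2$. Let $H\to T$ classify the diagrams
\[
E\supset E'\subset E''
\]
in which $E/E'$ has length one at $y_1$, and $E''/E'$ has length one at $y_2$. This is a tower of two $\PP^{r-1}$-bundles. The line bundle $\cO(y_1-y_2)$ has a unique $r$-th root which is trivial along the diagonal of $T$. Tensoring $E''$ by it defines a map $j\colon H\to\cM$.

\begin{lemma}\label{canonical}
We have $j^*\omega\cong\omega_{H/T}^2$, and hence $j^*\omega^{(1-p)/2}\cong\omega_{H/T}^{1-p}$.
\end{lemma}
\begin{proof}
A line bundle on $H$ is determined by its restriction to the generic fibre $\PP^{r-1}\times\PP^{r-1}$. There $\det R\Gamma(E'')\cong\cO(-1,-1)$. The flags at $D$ are constant, so $j^*\omega$ is the $2r$-th power of this bundle \cite{LS}.
\end{proof}

Where $t_1t_2\neq0$, the bundles $E''$ and $E$ agree over $\Spec A/J$. This identifies $j^*\underline Q$ there with the constant bundle $Q$. Sections of $j^*\underline Q$ thus become elements of $Q\otimes\cO_T[1/t_1t_2]$.

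\begin{lemma}\label{divisible}
We have $H^0(H,j^*\underline Q)\subset Q\otimes t_1t_2\cO_T$.
\end{lemma}
\begin{proof}
The group $\Gamma(k)$ acts on $E$ over $X\setminus D$, hence on $H$ and $j^*\underline Q$. So the module of sections is stable under $G(k)$, and the same holds for $Q'$. Since $Q'$ is simple, Burnside's theorem gives $H^0(H,j^*\underline{Q'})=Q'\otimes\mathfrak b$ for some fractional ideal $\mathfrak b$.

Restrict to the section of $H\to T$ given by
\[
E''=\operatorname{diag}\bigl(t-t_1,1,\dots,1,(t-t_2)^{-1}\bigr)E.
\]
Take a vector of $Q'$ whose weight at $y$ is $(\lambda_1,\dots,\lambda_r)$, with $\sum\lambda_i=0$. Passing from the frame of $E$ to that of $E''$ multiplies it by $\pm t_1^{-\lambda_1}t_2^{\lambda_r}$. As the factor at $y$ is non-trivial, some weight has $\lambda_1>0>\lambda_r$. Hence $\mathfrak b\subset t_1t_2\cO_T$.

Now let $f$ be a section of $j^*\underline Q$. For every $\gamma\in G(k)$, the section $(\gamma-1)f$ lies in $j^*\underline{Q'}$, so it is divisible by $t_1t_2$. The linear maps $\gamma-1$ have no common kernel on $Q$. Therefore $f$ is itself divisible by $t_1t_2$.
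\end{proof}

\subsection{The trace along the family}
In the same way $j^*\cW$ is identified with the constant bundle $\cW_E$ where $t_1t_2\neq0$. Since $(t-t_2)E''\subset E$, and at most one $z_j$ equals $y$, the resulting rational map $j^*\cW\to\cW_E\otimes\cO_H$ becomes regular after multiplication by $t_1t_2$. By Lemma \ref{canonical} we obtain
\[
t_1t_2\,j^*\psi\in\cW_E\otimes H^0\bigl(H,\omega_{H/T}^{1-p}\otimes F^*j^*\underline Q\bigr).
\]
The trace of the relative Frobenius of $H/T$, together with flat base change, maps the second factor to $F_T^*H^0(H,j^*\underline Q)$. Let $\varphi(t_1,t_2)$ be the trace of $j^*\psi$, a function with values in $\cW_E\otimes F^*Q$. By Lemma \ref{divisible}, $t_1t_2\varphi$ is divisible by $(t_1t_2)^p$. In particular
\begin{equation}\label{vanishing}
\ord_{t_1}\varphi(t_1,t_1)\geq2p-2.
\end{equation}

We now compute $\varphi$ along the diagonal. Put $\tau=t-t_1$. Over $\Spec k[[t_1]]$, the scheme $H$ has an open subset $T^*\PP^{r-1}\times\Spec k[[t_1]]$, on which $E'$ is cut out by $\xi$ and
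\[
E''=(1-v\xi/\tau)E,\qquad\xi v=0.
\]
There $j$ factors through the map $\Omega\to\cM$ at the point $y_1$. All invertible functions on this open set come from the base. So Lemma \ref{canonical} identifies the canonical trivialisation of $j^*\omega$ with the square of the symplectic volume form, up to a unit of $k[[t_1]]$.

In the coordinates of Corollary \ref{hasse}(b), the volume form is $\pm\prod du_i\wedge dw_i$. Over $k((t_1))$ the trace is constant along the fibre of $H$. Its value at $u=w=0$ is the coefficient of $\prod(u_iw_i)^{p-1}$ in $\psi_{E,y_1}(1-v\xi/\tau)$, up to the above unit. Corollary \ref{hasse}(b) and \eqref{action} now give
\[
\varphi(t_1,t_1)=\text{unit}\cdot\langle h,\psi_{E,y_1}\rangle=\text{unit}\cdot h(t_1)\,\psi(E).
\]

Since $\psi(E)\neq0$, it follows from \eqref{vanishing} that $\ord_yh\geq2p-2$. But the spike divisor is reduced by Proposition \ref{general}, so Lemma \ref{order} gives $\ord_yh\leq p+3r-2$. As $p>3r$, this is a contradiction. \qed

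\appendix

\section{Representations of the current group}

\subsection{Factorisation through a finite quotient}
The following statement is familiar in characteristic zero. We include a proof which is valid in any characteristic.

\begin{lemma}\label{current}
If $P$ is finite-dimensional, every homomorphism of group functors $\rho\colon\Gamma\to\GL(P)$ factors through some $G_J$.
\end{lemma}
\begin{proof}
Let $e(a)$ and $f(a)$ be the upper and lower elementary matrices of the top left $\SL_2$, and put $I=\{a\in A:\rho(e(a))=1\}$. Conjugation by the constant torus shows that $I$ is a $k$-subspace. So $\rho\circ e$ factors through the vector group $A/I$, on whose points it is injective. Hence $A/I$ is finite-dimensional, and the kernel of $A/I\to\GL(P)$ is infinitesimal.

Take $0\neq a\in I$ and $b\in A$. Over $k[\epsilon]/(\epsilon^\nu)$, with $u=1+\epsilon ab$, we have
\[
e(a)f(\epsilon b)=f(\epsilon b/u)\operatorname{diag}(u,u^{-1})\,e(a/u).
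\]
Grade $P$ by the constant torus of $\SL_2$. The three factors on the right act by block lower unitriangular, block diagonal and block upper unitriangular matrices, and the left-hand side acts by a block lower unitriangular matrix. Such a factorisation is unique, so $\rho(e(a/u))=1$. Now $a/u=a-\epsilon a^2b+\cdots$, and $\nu$ is arbitrary, so $a^2b\in I$. Put $J=a^2A$. By conjugation, $\rho$ factors through $A/J$ on every root subgroup.

Consider the open set of $G_J$ on which the leading principal minors are units. Gaussian elimination writes its elements as products of elementary matrices whose entries are regular functions. Applying $\rho$ to the factors defines a morphism $\rho'$ from this open set to $\GL(P)$. The same formulas hold on the formal neighbourhood $\widehat\Gamma$ of the identity in $\Gamma$, so $\rho=\rho'$ on $\widehat\Gamma$. As $\widehat\Gamma$ surjects onto the formal group of $G_J$, the rational map $\rho'$ is multiplicative. It therefore extends to a homomorphism on $G_J$.

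The locus in $\Gamma$ where $\rho=\rho'$ is a closed subgroup containing $\widehat\Gamma$, so it is also open. It remains to see that $\Gamma$ is connected. Since $A$ is a Dedekind ring, $\SL_r(A)$ is generated by $\SL_2(A)$ and the elementary matrices. Let $(a,b)$ be the first column of $\gamma\in\SL_2(A)$; we may assume $b\neq0$. The vector $\bigl((1-\lambda)a+\lambda,(1-\lambda)b\bigr)$ is unimodular for all $\lambda$ outside a finite set which contains neither $0$ nor $1$. Complete it to a matrix over this open subset of the line. Up to elementary matrices, the resulting curve joins $\gamma$ to the identity.
\end{proof}

\section{The Green function of the universal oper}\label{appgreen}

\subsection{Two facts about the centre}
We work over $\CC$, and use the following results from \cite[Chapters 7 and 13]{Mol}.

First, let $\mathbf e$ be the matrix with entries $e_{ab}[-1]$, and let $\operatorname{Sym}_j$ be the symmetriser on $(\CC^r)^{\otimes j}$. Then
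\begin{equation}\label{symmetriser}
\operatorname{tr}\bigl(\operatorname{Sym}_j\,(\partial-\mathbf e_1)\cdots(\partial-\mathbf e_j)\bigr)\cdot1\in\mathfrak z.
\end{equation}
This is usually stated with plus signs; the two forms are exchanged by the automorphism $e_{ab}\mapsto-e_{ba}$.

Second, pushing distributions forward along the Gauss projection $n_-an_+\mapsto a$ is an injective homomorphism of differential algebras on $\mathfrak z$. This is the affine Harish-Chandra homomorphism. It sends $\mathbf L$ to $(\partial+e_{11}[-1])\cdots(\partial+e_{rr}[-1])$.

\subsection{Proof of Proposition \ref{green}}
Let $G_j\in U$ be the distribution $\sum_{|a|=j}a_1!\cdots a_r!\,c_{aa}$. Let $\Pi=vv^*$ run over the orthogonal projectors of rank one, with the invariant probability measure. The mean of $v^a\bar v^b$ over the unit sphere is $\delta_{ab}\,a_1!\cdots a_r!\,(r-1)!/(|a|+r-1)!$. Also $\log(1-x\Pi/\tau)=-\sum_l\Pi[-l]x^l/l$. Hence
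\begin{equation}\label{series}
\sum_{j\geq0}G_j\frac{x^{j+r-1}}{(j+r-1)!}=\frac{x^{r-1}}{(r-1)!}\int\exp\Bigl(-\sum_{l\geq1}\Pi[-l]\frac{x^l}{l}\Bigr)\,d\Pi.
\end{equation}
The exponential equals $\sum_j\frac{x^j}{j!}(\partial-\Pi[-1])^j\cdot1$. By Schur's lemma, $\binom{j+r-1}{j}\int\Pi^{\otimes j}d\Pi=\operatorname{Sym}_j$. So $G_j$ is the element \eqref{symmetriser}, and it is central. It now suffices to compare the Harish-Chandra images of $G_j$ and $g_j$.

The $i$-th leading principal minor of $1-x\Pi/\tau$ is $1-x_i/\tau$, where $x_i=x(\Pi_{11}+\dots+\Pi_{ii})$. These numbers are uniformly distributed on the simplex
\[
0=x_0\leq x_1\leq\dots\leq x_r=x,
\]
whose volume is $x^{r-1}/(r-1)!$. Put $\phi_i(x)=\sum_le_{ii}[-l]x^{l-1}=e^{x\partial}e_{ii}[-1]$. The Harish-Chandra image of \eqref{series} is then
\[
\Phi(x)=\int\exp\Bigl(-\sum_{i=1}^r\int_{x_{i-1}}^{x_i}\phi_i\Bigr)\,dx_1\cdots dx_{r-1}.
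\]
Applying $d/dx+\phi_r$ gives the analogous integral for $\phi_1,\dots,\phi_{r-1}$. By induction,
\[
\Bigl(\frac d{dx}+\phi_1\Bigr)\cdots\Bigl(\frac d{dx}+\phi_r\Bigr)\Phi=0,\qquad\Phi=\frac{x^{r-1}}{(r-1)!}+O(x^r).
\]
Reducing $(d/dx)^{j+r-1}$ modulo this operator shows that $\Phi^{(j+r-1)}(0)$ is the Harish-Chandra image of $g_j$. By \eqref{series} it is also that of $G_j$. Hence $G_j=g_j$. \qed

\end{document}
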